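\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.45cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\newcommand{\Ind}{\textnormal{Ind}}
\newcommand{\Ord}{\textnormal{Ord}}
\newcommand{\Dim}{\textnormal{Dim}}
\newcommand{\Supp}{\textnormal{Supp}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\SL}{\textnormal{SL}}
\newcommand{\St}{\textnormal{St}}
\newcommand{\rR}{\textnormal{R}}
\newcommand{\rH}{\textnormal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title[Small representations of $\GL_n(\Qp)$]{Derived right adjoints of parabolic induction: the small representations of $\GL_n(\Qp)$}
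\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime, and let $G=\GL_n(\Qp)$ with $n\geq 4$. We classify the irreducible admissible mod $p$ representations of $G$ of Gelfand--Kirillov dimension less than $2n-4$, and show in particular that none of them is supersingular. We then calculate their derived right adjoints along the two largest proper parabolic subgroups. This gives a description of all admissible mod $p$ representations, and of all absolutely irreducible admissible unitary Banach representations, in the same range of dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Parabolic induction builds every irreducible admissible mod $p$ representation of a $p$-adic reductive group out of the \textbf{supersingular} representations of its Levi subgroups (\cite{herzig}, \cite{AHHV}). The latter have been classified only for $\GL_2(\Qp)$ and a few closely related groups.

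This gap limits what can be said about the right adjoint $\cR_P^G$ of $\Ind_P^G$ constructed by Vign\'eras \cite{vigneras}. In \cite{koziol}, Kozio\l{} goes through the list of irreducible representations $\pi$ of $\SL_2(\Qp)$, calculates every $\rR^i\cR_B^G(\pi)$, and expresses the hope of treating other groups. Hoff--Meier--Spie\ss{} \cite{HMS} have since identified $\rR^i\cR_P^G$ with Emerton's higher ordinary parts on all admissible representations, and Heyer's geometrical lemma \cite{heyer2} deals with induced representations. What is missing in higher rank is the list itself.

Over $\mathbb{C}$, one way into such a classification is to order representations by size and begin with the smallest. The measure of size in our setting is the Gelfand--Kirillov dimension $\Dim(\pi)$, the exponent of growth of the invariants of $\pi$ under principal congruence subgroups. Upper bounds for it have been proved for representations of $\GL_2$ of arithmetic origin (\cite{BHHMS}, \cite{sorgdrager}). As for lower bounds, Ardakov--Wadsley \cite{AW} prove an analog of Bernstein's inequality in characteristic $0$, and Timmins \cite{timmins} excludes dimension one mod $p$ for split semisimple groups over proper extensions of $\Qp$. These lower bounds concern compact groups, and do not say which representations of $G$ are small. Our main result answers this question.

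\begin{thm*}
Let $G=\GL_n(\Qp)$ with $n\geq4$, and let $Q_1,Q_2$ be the standard parabolic subgroups of types $(1,n-1)$ and $(n-1,1)$. An irreducible admissible $\overline{\mathbb{F}}_p$-representation $\pi$ of $G$ satisfies $\Dim(\pi)<2n-4$ if and only if it is one of the following:
\begin{enumerate}
\item a character of $G$;
\item $\Ind_{Q_j}^G(\chi)$, where $\chi$ is a character of $Q_j$ which does not extend to $G$;
\item $\Ind_{Q_j}^G(\eta)/\eta$, where $\eta$ is a character of $G$.
\end{enumerate}
In particular, every supersingular representation of $G$ has dimension at least $2n-4$.
\end{thm*}

There is no hypothesis on $p$, on the weights of $\pi$, or on its origin. The range is the largest possible, since a character of the parabolic subgroup of type $(2,n-2)$ induces to a representation of dimension $2n-4$. To our knowledge this is the first classification, in a range of dimensions, of the infinite-dimensional mod $p$ representations of a simple group of higher rank.

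With the list in hand, we calculate the $\rR^i\cR_{Q_j}^G(\pi)$ in Section \ref{sec:adjoint}. It turns out that $\rR^1\cR_{Q_j}^G$ vanishes throughout. From this we obtain the structure of every admissible representation of dimension less than $2n-4$, along with Emerton's finite length conjecture \cite[Conj. 2.3.7]{emerton1} in this range (Corollary \ref{cor:structure}). We also obtain the analog of the theorem for unitary Banach representations (Corollary \ref{cor:banach}).

A few words on the proof. Its outline comes from Howe's theory of rank (\cite{howe}, and \cite{scaramuzzi} for $\GL_n$): one restricts $\pi$ to the unipotent subgroup of $2\times(n-2)$ matrices, and shows that only characters of rank one occur. A smooth mod $p$ representation of $\Qp^d$ is not a sum of characters. It is, however, a module over a perfect ring, as in Colmez's work \cite{colmez}, and so it has a support made of characters with values in perfectoid fields. If $\pi$ is small, Siegel's lemma yields polynomials of low degree which nearly vanish on the support. To use them we need a zero estimate which has the shape of a four exponentials theorem (Proposition \ref{prop:four}). We prove it with the classification of vector bundles on the Fargues--Fontaine curve. The estimate confines the support to a union of linear subspaces defined over $\Qp$, and this forces a Jacquet module of $\pi$ to be nonzero.

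The argument does not cover $\GL_3(\Qp)$, and we do not decide whether a supersingular representation of dimension exactly $2n-4$ exists. The base field $\Qp$ is used in an essential way: we need there to be no line bundle on the curve of degree strictly between those of $\cO$ and $\cO(1)$.

\section{Preparation}

\subsection{}\label{sec:dim}
Let $k=\overline{\mathbb{F}}_p$ and $G=\GL_n(\Qp)$. Representations are smooth and defined over $k$ unless we say otherwise. Set $K_m=1+p^m\textnormal{M}_n(\Zp)$. If $\pi\neq0$ is admissible, there is an integer $\Dim(\pi)$ such that $\dim_k\pi^{K_m}$ lies between two positive constant multiples of $p^{m\Dim(\pi)}$ (\cite[Prop. 2.18]{EP}, \cite[\S 5.1]{BHHMS}). Admissible representations form an abelian category of artinian objects, and the dimension of an extension is the larger of the dimensions of its two ends. Counting double cosets gives
\begin{equation}\label{dimind}
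\Dim(\Ind_P^G(\sigma))=\dim(G/P)+\Dim(\sigma).
\end{equation}
Hence the generalized Steinberg representation $\St_P=\Ind_P^G(\mathbf{1})/\sum_{P'\supsetneq P}\Ind_{P'}^G(\mathbf{1})$ has dimension $\dim(G/P)$.

We use the following from \cite[Thm. 1.1, Cor. 1.2]{herzig}. An irreducible admissible representation of $G$ is either supersingular, or a twist of some $\St_P$, or equal to $\Ind_P^G(\sigma)$ with $P\neq G$ and $\sigma$ irreducible admissible. A supersingular representation is not a subquotient of any such $\Ind_P^G(\sigma)$. The representations listed in the main theorem are irreducible.

\subsection{}\label{sec:HMS}
Let $Q=MN$ be a parabolic subgroup with opposite $Q^-=MN^-$, and let $W$ be a representation of $Q^-$. We write $\cH^i(W)$ for the $M$-representation obtained from $\rH^i(N_0^-,W)$, where $N_0^-\subset N^-$ is compact open, by inverting the Hecke action of the contracting elements of $M$. Its underlying space is the colimit, along corestriction, of the $\rH^i(N',W)$ for $N'\subset N^-$ compact open. The $\cH^i$ form a $\delta$-functor and commute with filtered colimits. For an admissible $G$-representation $\pi$, we have
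$$\rR^i\cR_Q^G(\pi)\cong\rH^i\Ord_{Q^-}(\pi)\cong\cH^i(\pi)$$
by \cite[\S 1]{HMS}. These representations and the Jacquet module $\pi_{N^-}$ are admissible \cite[\S\S 3.4, 3.6]{emerton2}.

\subsection{}\label{sec:FF}
The letter $L$ will denote an algebraically closed field containing $k$, complete for a nontrivial real valuation $v$, with ring of integers $\cO_L$ and maximal ideal $\fm$. We write $V$ for the set $\fm$ with the group law $x\oplus y=x+y+xy$. This is a $\Qp$-vector space, isomorphic to $1+\fm$.

We recall what we need about the Fargues--Fontaine curve of $L$ and its period ring $B$ (\cite[\S 4.4, \S 8.2]{FF}). Every vector bundle on the curve is a sum of stable bundles $\cO(\lambda)$ with $\lambda\in\mathbb{Q}$. Closed points have degree $1$. We have $\rH^0(\cO)=\Qp$, and $\rH^0(\cO(\lambda))=0$ for $\lambda<0$. Let $\cG_h$ be the reduction mod $p$ of the formal group with logarithm $\sum_{i\geq0}p^{-i}T^{p^{hi}}$, so that $[p](T)=T^{p^h}$. Then
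$$f_h:\cG_h(\fm)\longrightarrow B^{\varphi^h=p}=\rH^0(\cO(1/h)),\qquad f_h(x)=\sum_{i\in\mathbb{Z}}p^{-i}[x^{p^{hi}}]$$
is an isomorphism of $\Qp$-vector spaces. The Artin--Hasse exponential $E$ gives an isomorphism $x\mapsto E(x)-1$ from $\cG_1(\fm)$ to $V$, and we use it to identify $V$ with $\rH^0(\cO(1))$.

\begin{lemma}\label{lem:pairing}
On global sections, every map $\cO(1/2)\to\cO(1)$ has the form $y\mapsto\delta(x,y)$ for some $x\in\fm$, where
$$\delta(x,y)=\prod_{l\in\mathbb{Z}}E\big(x^{p^l}y^{p^{-l}}\big)-1\in V\qquad\textnormal{for } y\in\cG_2(\fm).$$
\end{lemma}

\begin{proof}
The bundle $\cO(1/2)$ is the direct image of the line bundle of degree $1$ on the unramified double cover of the curve. By adjunction, each map to $\cO(1)$ is multiplication by some $f_2(x)$, followed by the trace $g\mapsto g+\varphi(g)/p$ from $B^{\varphi^2=p^2}$ to $B^{\varphi=p}$. Put $z_l=x^{p^l}y^{p^{-l}}$. Then
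$$f_2(x)f_2(y)=\sum_{l\equiv m \bmod 2}p^{-m}[z_l^{p^m}].$$
Applying $\varphi/p$ gives the terms with $l\not\equiv m$, so the trace is $\sum_lf_1(z_l)$.
\end{proof}

\section{A zero estimate}

For $S\subset\fm^d$ and $P\in\cO_L[\![X_1,\ldots,X_d]\!]$, put $v_S(P)=\inf_{x\in S}v(P(x))$. For $\rho>0$, let $B_\rho$ be the polydisc on which all coordinates have valuation at least $\rho$, and write $v_\rho$ for $v_{B_\rho}$. If $P=\sum c_IX^I$, then $v_\rho(P)=\min_I(v(c_I)+\rho|I|)$. Consequently, any two of the $v_\rho$ agree up to a bounded factor.

We call $S$ \textbf{thick} if there is an $a>0$ such that, for all large $N$ and all $P$,
$$v_S(P)\geq N\quad\Longrightarrow\quad v_1(P)\geq N/(\log N)^a.$$
Here $v_1$ may be replaced by any $v_\rho$. The polydisc $B_\rho\subset V^d$ is stable under $\GL_d(\Zp)$ and under translation by its own elements, and both act through power series. Thus thickness is preserved by $\GL_d(\Zp)$ and by translations of $V^d$.

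\begin{lemma}\label{lem:fibre}
Let $Y\subset V^d$ and $Y'\subset V^{d'}$ be thick, and let $\rho>0$. Suppose that $S\subset V^d\times V^{d'}$ contains, for each $y'\in Y'$, a set $(x\oplus Y)\times\{y'\}$ with $x\in B_\rho$. Then $S$ is thick. In particular, products of thick sets are thick.
\end{lemma}

\begin{proof}
Suppose $v_S(P)\geq N$. Thickness of $Y$ shows that $P$ has valuation at least $N/(\log N)^a$ on $B_\rho\times Y'$, for some $a$ independent of $P$. Now apply thickness of $Y'$ to $P(x,-)$ for each $x\in B_\rho$.
\end{proof}

The next lemma is Lagrange interpolation on a $p$-adic lattice. Valuation estimates of this kind also appear in \cite{arsovski}.

\begin{lemma}\label{lem:one}
A free $\Zp$-submodule $Y$ of rank $h$ in $\cG_h(\fm)$ is a thick subset of $\fm$. The same is true of a free $\Zp$-submodule of rank $1$ in $V$.
\end{lemma}

\begin{proof}
In both cases $[p](T)=T^q$ with $q=\#(Y/pY)$. By compactness, there are $\rho,b>0$ with $\rho\leq v\leq b$ on $Y\smallsetminus pY$. Let $y_1,\ldots,y_D$ represent $Y/p^jY$, where $D=q^j$. The difference of two points has the same valuation whether it is taken in the formal group or in $L$. For fixed $i$ and $e<j$, at most $q^{j-e}$ of the $y_l$ differ from $y_i$ by an element of $p^eY\smallsetminus p^{e+1}Y$, and for these $v(y_i-y_l)\leq bq^e$. Hence
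$$\sum_{l\neq i}v(y_i-y_l)\leq bjD.$$

Suppose $v_Y(P)\geq N$. Weierstrass division gives $P=P_1\prod_i(T-y_i)+P_2$ with $P_1\in\cO_L[\![T]\!]$ and $\deg P_2<D$. By Lagrange's formula, the coefficients of $P_2$ have valuation at least $N-bjD$. Therefore $v_\rho(P)\geq\min(\rho D,\,N-bjD)$. Taking $j$ maximal with $bjD\leq N/2$ makes this at least a constant multiple of $N/\log N$.
\end{proof}

\begin{propn}\label{prop:four}
Let $Y\subset V^2$ be a finitely generated $\Zp$-submodule of rank at least $2$. Suppose $Y$ is not contained in $a\otimes V$ for any $a\in\Qp^2$. Then $Y$ is thick.
\end{propn}

\begin{proof}
A nonzero element of $Y$ lies in at most one of the subspaces $a\otimes V$, and $Y\otimes\Qp$ is not a union of two proper subspaces. We may therefore shrink $Y$ and assume that it has rank $2$. A basis of $Y$ then defines a map $u:\cO^2\to\cO(1)^2$.

\medskip
\noindent\textit{Step 1. The map $u$ factors through $\cO\oplus\cO(1)$ or $\cO(1/2)$.}

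Suppose that the image of $u$ is a line bundle. It has a nonzero section and a nonzero map to $\cO(1)$, so it is $\cO$ or $\cO(1)$. In the first case $Y$ has rank $1$, and in the second it lies in some $a\otimes V$. Both are excluded, so $u$ is injective, with cokernel of length $2$. Choose a bundle $\cE$ of degree $1$ with $\cO^2\subset\cE\subset\cO(1)^2$. Its slopes are at most $1$, so it is $\cO\oplus\cO(1)$ or $\cO(1/2)$.

\medskip
\noindent\textit{Step 2. The case $\cE=\cO\oplus\cO(1)$.}

Here $\rH^0(\cE)=\Qp\oplus V$, so $Y$ meets the summand $V$ nontrivially. The image of this summand in $V^2$ has the form $a\otimes V$. After applying an element of $\GL_2(\Zp)$, we find elements $(y,0)$ and $(z,z')$ of $Y$ with $y,z'\neq0$. Lemmas \ref{lem:fibre} and \ref{lem:one} show that $Y$ is thick.

\medskip
\noindent\textit{Step 3. The case $\cE=\cO(1/2)$.}

By Lemma \ref{lem:pairing}, the inclusion $\cE\subset\cO(1)^2$ is given on sections by an injective linear map
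$$\gamma:\cG_2(\fm)\longrightarrow V^2,\qquad\gamma(y)=(\delta(x_1,y),\delta(x_2,y)),$$
and $Y=\gamma(Y_0)$ for some $Y_0$ of rank $2$. We will trade $Y_0$ for a better lattice. Each of the two projections $\cE\to\cO(1)$ is nonzero. Since $\cE$ is stable of slope $1/2$, each is surjective, with kernel $\cO$. Thus there are $y_1,y_2$ with $\gamma(y_1)=(t_1,0)$ and $\gamma(y_2)=(0,t_2)$, where $t_1,t_2\neq0$. Put $Y_1=\Zp y_1+\Zp y_2$. Then $\gamma(Y_1)=\Zp t_1\times\Zp t_2$ is thick. Choose $\rho$ with $Y_1\subset B_\rho$.

Suppose $v_Y(P)\geq N$. Let $j\geq0$ be minimal such that $p^jv(x_i)\geq N$ for $i=1,2$, so that $p^j=O(N)$. Define $\gamma_j$ by keeping only the factors with $l\leq j$ in the formula for $\delta$. Its coordinates are power series in $y^{1/p^j}$ over $\cO_L$ without constant term. For every $y\in\fm$, the points $\gamma_j(y)$ and $\gamma(y)$ agree modulo elements of valuation at least $N$. Hence
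$$H(y)=P(\gamma_j(y))^{p^j}\in\cO_L[\![y]\!]$$
satisfies $v_{Y_0}(H)\geq p^jN$. Now $Y_0$ is thick by Lemma \ref{lem:one}, and $\log(p^jN)=O(\log N)$. We get $v_\rho(H)\geq p^jN/(\log N)^a$ for some $a$ independent of $P$ and $N$. It follows that $P$ has valuation at least $N/(\log N)^a$ on $\gamma(Y_1)$. As this set is thick, so is $Y$.
\end{proof}

\section{Supports of smooth representations}

In this section, $A$ is a $\Qp$-vector space of finite dimension $d$ and $\pi$ is any smooth representation of $A$. Lines and planes in $A$ are $\Qp$-subspaces.

\subsection{}
Choose a basis $u_1,\ldots,u_d$ of $A$, and set $X_i=u_i-1$ in the group ring. Then $\pi$ is a module over the perfect local domain
$$R_A=\bigcup_{m\geq0}k[\![X_1^{1/p^m},\ldots,X_d^{1/p^m}]\!],$$
the union of the Iwasawa algebras of the lattices in $A$. We denote its maximal ideal by $\fn_A$.

A \textbf{point} of $A$ is a continuous character $\xi:A\to1+\fm$, for some field $L$ as in \S\ref{sec:FF}. We also regard $\xi$ as a linear map $A\to V$, or as the element $(\xi(u_i)-1)_i$ of $V^d$. It defines a homomorphism $R_A\to\cO_L$, written $g\mapsto g(\xi)$. Put $v(\xi)=\min_iv(X_i(\xi))$. A change of basis alters $v(\xi)$ by a bounded factor.

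For $w\in\pi$ with annihilator $J_w\subset R_A$, we define
$$\Supp(w)=\Big\{\textnormal{nontrivial points }\xi\ :\ \inf_{g\in J_w}v(g(\xi))>0\Big\},$$
and we let $\Supp(\pi)$ be the union of the $\Supp(w)$. Let $Z\subset A$ be a line. The annihilator of the image of $w$ in the coinvariants $\pi_Z$ contains $J_w$ and all the $(z-1)^{1/p^m}$ with $z\in Z$. Therefore
\begin{equation}\label{suppcoinv}
\Supp(\pi_Z)\subset\{\xi\in\Supp(\pi):\xi\textnormal{ is trivial on }Z\}.
\end{equation}

\begin{lemma}\label{lem:null}
For each $w\in\pi$ there is a constant $c_w$ with the following property: if $g\in\fn_A$ satisfies $v(g(\xi))\geq c_wv(\xi)$ for all $\xi\in\Supp(w)$, then $gw=0$. In particular, an element of $\fn_A$ which vanishes on $\Supp(\pi)$ annihilates $\pi$.
\end{lemma}

\begin{proof}
Choose $c,e$ with $X_i^{p^c}\in J_w$ for all $i$ and $p^e\geq d$. Put $c_w=p^{c+e+1}$ and $g'=g^{1/p^e}$. For every nontrivial point $\xi$, there is an $h\in J_w$ with
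\begin{equation}\label{strict}
v(h(\xi))<v(g'(\xi)).
\end{equation}
Indeed, if $\xi\in\Supp(w)$ we can take one of the $X_i^{p^c}$, and otherwise $J_w$ has elements of arbitrarily small valuation at $\xi$.

Let $O$ be a valuation ring of the fraction field of $R_A$ containing $R_A$. We claim that $g'\in J_wO$. This is clear if some $X_i$ is a unit in $O$. If not, let $X$ be an $X_i$ of least valuation, let $\mathfrak{p}$ be the radical of $XO$, and let $\mathfrak{q}=\bigcap_jX^jO$. Then $(O/\mathfrak{q})_{\mathfrak{p}}$ is a valuation ring of rank one, which we embed in some $\cO_L$. The resulting map $R_A\to\cO_L$ sends each $X_i$ into $\fm$ and does not kill $X$, so it comes from a nontrivial point $\xi$. For $h$ as in \eqref{strict} we have $h\notin g'O$, and so $g'\in hO$.

By the valuative criterion, $g'$ is integral over $J_w$. It is then integral over the contraction of $J_w$ to one of the regular local rings $k[\![X_i^{1/p^m}]\!]$, which have dimension $d$. The Brian\c{c}on--Skoda theorem \cite{LS} says that the $d$-th power of the integral closure of an ideal in such a ring lies in the ideal. Hence $(g')^d\in J_w$, and $g\in J_w$.
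\end{proof}

\subsection{}
We say that a point is \textbf{rational} on a plane $D\subset A$ if it is trivial on some line of $D$.

\begin{lemma}\label{lem:peak}
Let $D$ be a plane, let $S$ be a compact set of lines of $D$, and let $\xi_0$ be a point of $D$ which is nontrivial on every line in $S$. For all $c,\epsilon>0$, there is an $f\in\fn_D$ such that $v(f(\xi_0))<\epsilon$, and such that $v(f(\xi))\geq c\,v(\xi)$ for every point $\xi$ of $D$ which is trivial on a line in $S$.
\end{lemma}

\begin{proof}
We write $D$ multiplicatively. Cover $S$ by finitely many small balls and take a product of functions. This reduces us to the case where $S$ consists of the lines through $u'u^{-a}$ with $a\in\Zp$, for some basis $u,u'$ of $D$. By compactness, there is a $b$ with $v(\xi_0(u')-\xi_0(u)^a)\leq b$ for all $a\in\Zp$. Put
$$W_j=\prod_{a=0}^{p^j-1}(u'-u^a)\in\fn_D.$$
Then $v(W_j(\xi_0))\leq bp^j$. Suppose on the other hand that $\xi(u')=\xi(u)^{a_0}$ with $a_0\in\Zp$. For $0\leq e<j$, there are $(p-1)p^{j-e-1}$ factors for which $a-a_0$ has $p$-adic valuation $e$, and each has valuation $p^ev(\xi)$ at $\xi$. Hence $v(W_j(\xi))\geq jp^{j-1}v(\xi)$. We take $f=W_j^{1/p^{j+l}}$, choosing first $l$ and then $j$ large.
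\end{proof}

\begin{lemma}\label{lem:remove}
Let $\xi_0\in\Supp(\pi)$, and let $Z\subset D$ be a line and a plane in $A$ such that $\xi_0$ is trivial on $Z$ but not on $D$. Assume one of the following:
\begin{enumerate}
\item[(a)] every point of $\Supp(\pi)$ is rational on $D$;
\item[(b)] there is a plane $D'$ on which $\xi_0$ is not rational, and every point of $\Supp(\pi)$ is rational on $D$ or on $D'$.
\end{enumerate}
Then $\pi_Z\neq0$.
\end{lemma}

\begin{proof}
Suppose $\pi_Z=0$, and choose $w$ with $\xi_0\in\Supp(w)$. The augmentation ideal of $k[Z]$ is an increasing union of principal ideals, so $w=(z-1)w'$ for some $z\in Z$ and $w'\in\pi$. Complete $z$ to a basis $u,z$ of $D$. If a point $\xi$ is trivial on the line through $zu^{-a}$ with $a\in p^e\Zp$, then $v(\xi(z)-1)\geq p^ev(\xi|_D)$. Let $S$ be the compact set of all the other lines of $D$. It does not contain $Z$, which is the only line of $D$ on which $\xi_0$ is trivial.

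Fix $\epsilon>0$, and let $e$ and $c$ be large. Let $f\in\fn_D$ be given by Lemma \ref{lem:peak} for $S$. In case (b), let $f'\in\fn_{D'}$ be given by the same lemma for the set of all lines of $D'$. In case (a), put $f'=1$. The quantities $v(\xi|_D)$ and $v(\xi|_{D'})$ are at least a fixed multiple of $v(\xi)$. Therefore, at each $\xi\in\Supp(\pi)$, one of $f$, $f'$ and $z-1$ has valuation at least $c_{w'}v(\xi)$. Lemma \ref{lem:null} gives
$$ff'w=ff'(z-1)w'=0.$$
Thus $J_w$ contains an element of valuation less than $2\epsilon$ at $\xi_0$. Since $\epsilon$ is arbitrary, this contradicts $\xi_0\in\Supp(w)$.
\end{proof}

\subsection{}
Now let $A=E_1\otimes E_2$ with $\dim E_1=2$ and $\dim E_2\geq2$. A point is of \textbf{type 1} if it is trivial on $e\otimes E_2$ for some nonzero $e\in E_1$. It is of \textbf{type 2} if it is trivial on $E_1\otimes H$ for some hyperplane $H\subset E_2$. We call points of either type \textbf{decomposable}. They are the products of a $\Qp$-valued linear form on one factor and a $V$-valued linear form on the other.

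\begin{propn}\label{prop:coinv}
If $\pi\neq0$ and every point of $\Supp(\pi)$ is decomposable, then $\pi_Z\neq0$ for some line $Z$ spanned by a pure tensor.
\end{propn}

\begin{proof}
If $\Supp(\pi)$ is empty, then $A$ acts trivially by Lemma \ref{lem:null}, and we are done. Note that points of type 1 are rational on every plane $E_1\otimes e'$, and that points of type 2 are rational on every plane $e\otimes E'$ with $E'\subset E_2$.

Suppose that some $\xi_0\in\Supp(\pi)$ is not of type 2. Choose a basis $e,e_1$ of $E_1$ with $\xi_0$ trivial on $e\otimes E_2$. The restriction of $\xi_0$ to $e_1\otimes E_2$ has rank at least $2$, so it is injective on some plane $D'=e_1\otimes E'$. Pick a nonzero $e'\in E'$, and apply Lemma \ref{lem:remove}(b) with $D=E_1\otimes e'$ and $Z=\Qp(e\otimes e')$.

Suppose instead that every point of $\Supp(\pi)$ is of type 2. Pick one such point $\xi_0$, trivial on $E_1\otimes H$ and nontrivial on $\Qp(e\otimes e'')$. Pick a nonzero $e'\in H$, and apply Lemma \ref{lem:remove}(a) with $D=e\otimes\langle e',e''\rangle$ and $Z=\Qp(e\otimes e')$.
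\end{proof}

\section{Small representations}

We return to $G=\GL_n(\Qp)$. For $r+s=n$, let $A_r\cong\textnormal{M}_{r\times s}(\Qp)=\Qp^r\otimes\Qp^s$ be the unipotent radical of the standard parabolic subgroup of type $(r,s)$. We view its points as $r\times s$ matrices with entries in $V$.

\begin{propn}\label{prop:growth}
Let $\pi$ be an admissible representation of $G$, and let $\xi\in\Supp(\pi|_{A_r})$. If the $\Zp$-span $Y\subset V^r$ of the columns of $\xi$ is thick, then $\Dim(\pi)\geq rs$.
\end{propn}

\begin{proof}
Suppose that $\theta=\Dim(\pi)/rs<1$. Choose $w$ with $\xi\in\Supp(w)$, and choose $c\geq1$ such that $K_c$ fixes $w$. Let $\kappa>0$ be a lower bound for $v(g(\xi))$ as $g$ runs over $J_w$. The ideal $J_w$ is stable under conjugation by $\textnormal{diag}(1_r,h)$ for $h\in1+p^c\textnormal{M}_s(\Zp)$. The orbit of $\xi$ under these elements is $S=\xi\oplus(p^cY)^s$. Thus every element of $J_w$ has valuation at least $\kappa$ on $S$. The set $p^cY$ is thick, since multiplication by $p^c$ raises coordinates to the power $p^c$. By Lemma \ref{lem:fibre}, $S$ is thick too.

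Let $t=\textnormal{diag}(p1_r,1_s)$ and $\Lambda=\textnormal{M}_{r\times s}(\Zp)\subset A_r$. The vector $t^mw$ is fixed by $K_{m+c}$, which is normalized by $\Lambda$. Hence
$$\dim_k\big(k[p^{-m}\Lambda]\,w\big)=\dim_k\big(k[\Lambda]\,t^mw\big)\leq\dim_k\pi^{K_{m+c}}=O(p^{m\theta rs}).$$
By counting monomials, we find a nonzero polynomial $P_m$ over $k$ in $rs$ variables, of degree $O(p^{m\theta})$, such that $P_m(X_{ij}^{1/p^m})\in J_w$. The $p^m$-th power of this element is a nonzero polynomial $g_m\in k[X_{ij}]$ of the same degree. It satisfies
$$v_S(g_m)\geq\kappa p^m,\qquad v_1(g_m)\leq\deg(g_m)=O(p^{m\theta}).$$
For large $m$, this contradicts the thickness of $S$.
\end{proof}

\begin{cor}\label{cor:support}
Let $\pi$ be an admissible representation of $G$.
\begin{enumerate}
\item If $n\geq2$ and $\Dim(\pi)<n-1$, then $\SL_n(\Qp)$ acts trivially on $\pi$.
\item If $n\geq4$ and $\Dim(\pi)<2n-4$, then every point of $\Supp(\pi|_{A_2})$ is decomposable.
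\end{enumerate}
\end{cor}

\begin{proof}
For $r=1$, the module $Y$ is thick for every nontrivial point, by Lemma \ref{lem:one}. So in case (1) the support of $\pi|_{A_1}$ is empty. Then $A_1$ acts trivially by Lemma \ref{lem:null}, and its conjugates generate $\SL_n(\Qp)$. For $r=2$, a point is indecomposable exactly when $Y$ satisfies the hypotheses of Proposition \ref{prop:four}. This gives (2).
\end{proof}

\begin{thm}\label{thm:jacquet}
Let $n\geq4$, and let $\pi\neq0$ be an admissible representation of $G$ with $\Dim(\pi)<2n-4$. Then $\pi_{A_1}\neq0$ or $\pi_{A_{n-1}}\neq0$.
\end{thm}

\begin{proof}
Write $U_{ij}$ for the root subgroups, and put $Z=U_{1n}$. Every line in $A_2$ spanned by a pure tensor is conjugate to $Z$. Corollary \ref{cor:support} and Proposition \ref{prop:coinv} therefore give $\pi_Z\neq0$.

The group $A_1A_{n-1}/Z$ is abelian. It is the direct sum of the space $\mathcal{X}=A_1/Z$ of row vectors and the space $\mathcal{Y}=A_{n-1}/Z$ of column vectors, both of length $n-2$. For a subspace $W$ of this group, let $I_W$ be the ideal of the group ring generated by the $u-1$ with $u\in W$. We write $I_x$ for $I_{\Qp x}$. These ideals are idempotent, because $u-1=(u^{1/p}-1)^p$. We claim that
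\begin{equation}\label{axes}
I_xI_y\,\pi_Z=0\qquad\textnormal{for all nonzero }x\in\mathcal{X},\ y\in\mathcal{Y}.
\end{equation}

A decomposable point of $A_2$ which is trivial on $U_{1n}$ is trivial on $U_{1,n-1}$ or on $U_{2n}$. By \eqref{suppcoinv} and Lemma \ref{lem:null}, the element $(u-1)(u'-1)$ kills $\pi_Z$ whenever $u\in U_{1,n-1}$ and $u'\in U_{2n}$. The middle block $\GL_{n-2}(\Qp)$ acts on $\pi_Z$, and it permutes transitively the pairs of nonzero vectors $(x,y)$ with $xy=0$. This proves \eqref{axes} for such pairs.

If $xy\neq0$, we use $n-2\geq2$ to choose $x',y'$ with $x'y=xy'=0$ and $x'y'=-xy$. By the case just treated, $\Qp x'$ and $\Qp y'$ act trivially on $\tau=I_xI_y\pi_Z$. Since $(x+x')(y+y')=0$, we get
$$\tau=I_xI_y\,\tau=I_{x+x'}I_{y+y'}\,\tau=0.$$

This proves \eqref{axes}, so $I_{\mathcal{X}}I_{\mathcal{Y}}\pi_Z=0$. If $\pi_{A_1}$ and $\pi_{A_{n-1}}$ were both zero, we would have $\pi_Z=I_{\mathcal{X}}\pi_Z=I_{\mathcal{Y}}\pi_Z$, and hence $\pi_Z=0$.
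\end{proof}

\begin{proof}[Proof of the main theorem]
The listed representations have dimension $0$ or $n-1$ by \eqref{dimind}, and $n-1<2n-4$.

Conversely, let $\pi$ be irreducible admissible with $\Dim(\pi)<2n-4$. By Theorem \ref{thm:jacquet}, it has a nonzero Jacquet module along $Q_1$ or $Q_2$. This module is admissible and finitely generated, so it has an irreducible admissible quotient $\sigma$. Then $\pi$ embeds in $\Ind_{Q_j}^G(\sigma)$, so it is not supersingular.

The only proper standard parabolic subgroups $P$ with $\dim(G/P)<2n-4$ are $Q_1$ and $Q_2$. By \S\ref{sec:dim}, $\pi$ is therefore a character, or a twist of $\St_{Q_j}$, or equal to $\Ind_{Q_j}^G(\sigma')$ with $\sigma'$ irreducible admissible. In the last case \eqref{dimind} gives $\Dim(\sigma')<n-3$. Corollary \ref{cor:support}(1), applied to $\GL_{n-1}(\Qp)$, shows that $\sigma'$ is a character. It does not extend to $G$, since $\pi$ is irreducible.
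\end{proof}

\section{Right adjoint calculations}\label{sec:adjoint}

Let $n\geq4$ and $\{Q,Q'\}=\{Q_1,Q_2\}$. Write $Q=MN$, so that $M\cong\GL_{n-1}(\Qp)\times\Qp^\times$ and $N^-\cong\Qp^{n-1}$. By a \textbf{small principal series} of $M$ we mean a representation induced from a character of a parabolic subgroup of $M$ with flag variety $\bbP^{n-2}$.

For the group $\Qp$, the trivial representation has $\cH^1=k$ and $\cH^0=0$, while $C_c^\infty(\Qp,k)$ has $\cH^0=k$ and $\cH^1=0$. The K\"unneth formula then gives, for a subspace $N_x\subset N^-$,
\begin{equation}\label{orbit}
\cH^i\big(C_c^\infty(N^-/N_x,k)\big)=\begin{cases}k&\textnormal{if }i=\dim N_x,\\0&\textnormal{otherwise.}\end{cases}
\end{equation}

\subsection{Characters}
Taking $N_x=N^-$ in \eqref{orbit}, we see that for a character $\eta$ of $G$,
$$\boxed{\rR^i\cR_Q^G(\eta)=\begin{cases}\textnormal{a character}&\textnormal{if }i=n-1,\\0&\textnormal{otherwise.}\end{cases}}$$

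\subsection{Degenerate principal series}
The group $Q^-$ has two orbits on $Q\backslash G$. The open one is a free $N^-$-orbit, and the closed one is a copy of $\bbP^{n-2}(\Qp)$ fixed pointwise by $N^-$. By \eqref{orbit}, they contribute in degrees $0$ and $n-1$ respectively. In degree $0$ the unit of the adjunction is an isomorphism \cite[Thm. 5.3]{vigneras}, and we obtain
$$\boxed{\rR^i\cR_Q^G(\Ind_Q^G(\chi))=\begin{cases}\chi&\textnormal{if }i=0,\\\textnormal{a small principal series}&\textnormal{if }i=n-1,\\0&\textnormal{otherwise.}\end{cases}}$$

On $Q'\backslash G$, the closed $Q^-$-orbit is a point. Its complement fibres over $\bbP^{n-2}(\Qp)$, and the fibres are $N^-$-orbits with stabilizers of dimension $n-2$. The functors $\cH^i$ of the open part are $M$-equivariant sheaves on $\bbP^{n-2}(\Qp)$, whose stalks are given by \eqref{orbit}. Hence
$$\boxed{\rR^i\cR_Q^G(\Ind_{Q'}^G(\chi))=\begin{cases}\textnormal{a small principal series}&\textnormal{if }i=n-2,\\\textnormal{a character}&\textnormal{if }i=n-1,\\0&\textnormal{otherwise.}\end{cases}}$$

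\subsection{Generalized Steinberg representations}
For $P\in\{Q,Q'\}$, the map $\rR^{n-1}\cR_Q^G(\eta)\to\rR^{n-1}\cR_Q^G(\Ind_P^G(\eta))$ is the inclusion of the constants into the functions on the closed orbit. In particular, it is injective. The long exact sequence gives
$$\boxed{\rR^i\cR_Q^G(\Ind_P^G(\eta)/\eta)=\begin{cases}\rR^i\cR_Q^G(\Ind_P^G(\eta))&\textnormal{if }i\neq n-1,\\\rR^{n-1}\cR_Q^G(\Ind_P^G(\eta))/\rR^{n-1}\cR_Q^G(\eta)&\textnormal{if }i=n-1.\end{cases}}$$

\subsection{Consequences}
By the main theorem, the formulas above cover every irreducible admissible $\pi$ with $\Dim(\pi)<2n-4$. We record three facts about such a $\pi$:
\begin{itemize}
\item $\rR^1\cR_{Q_j}^G(\pi)=0$ for $j=1,2$, because $n-2\geq2$;
\item $\cR_{Q_j}^G(\pi)$ is zero or a character;
\item $\cR_{Q_1}^G(\pi)$ and $\cR_{Q_2}^G(\pi)$ both vanish only if $\pi$ is a character.
\end{itemize}

\begin{cor}\label{cor:structure}
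Let $\pi$ be an admissible representation of $G$ with $\Dim(\pi)<2n-4$, and put $\tau_j=\cR_{Q_j}^G(\pi)$. Then $\rR^1\cR_{Q_j}^G(\pi)=0$, and $\SL_{n-1}(\Qp)$ acts trivially on $\tau_j$. Moreover, $\SL_n(\Qp)$ acts trivially on the cokernel of
$$\Ind_{Q_1}^G(\tau_1)\oplus\Ind_{Q_2}^G(\tau_2)\longrightarrow\pi.$$
If $\pi$ is finitely generated, then it has finite length.
\end{cor}

\begin{proof}
Since $\pi$ is artinian, it is the union of a well-ordered chain of subrepresentations with irreducible successive quotients. The functors $\cH^i$ commute with unions, so $\rR^1\cR_{Q_j}^G(\pi)=0$ by transfinite induction. The same applies to all subquotients of $\pi$, so $\cR_{Q_j}^G$ is exact on them. Thus $\tau_j$ is built out of characters, and the perfect group $\SL_{n-1}(\Qp)$ acts trivially on it.

Let $\pi'$ be the image of the displayed map. We have $\cR_{Q_j}^G(\pi')=\tau_j$, so $\cR_{Q_j}^G(\pi/\pi')=0$ for $j=1,2$. By exactness, every irreducible subquotient of $\pi/\pi'$ is a character. Hence $\SL_n(\Qp)$ acts trivially on $\pi/\pi'$.

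An admissible representation of an abelian group is a union of finite-dimensional subrepresentations. Applying this to $\tau_j$ shows that $\pi'$ is a union of subrepresentations of finite length. If $\pi$ is finitely generated, it also shows that $\pi/\pi'$ is finite-dimensional. Since $G$ is compactly generated, $\pi'$ is then finitely generated, and so it has finite length.
\end{proof}

Finally, let $\Pi$ be an admissible unitary Banach representation of $G$ over a finite extension of $\Qp$ with uniformizer $\varpi$. Let $\Pi^0$ be an invariant unit ball, and define $\Dim(\Pi)$ to be the dimension of $(\Pi^0/\varpi)\otimes k$.

\begin{cor}\label{cor:banach}
Suppose that $\Pi$ is absolutely topologically irreducible and that $\Dim(\Pi)<2n-4$. After a finite extension of scalars, $\Pi$ is either a character, or a quotient of the continuous induction of a unitary character of $Q_1$ or $Q_2$.
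\end{cor}

\begin{proof}
We first note that a nonzero admissible Banach representation of $(\Qp^\times)^d$ contains a character after a finite extension of scalars. Indeed, its dual is finitely generated over the Iwasawa algebra of $(\Zp^\times)^d$ with $p$ inverted. The quotient of the dual by a maximal ideal in its support is nonzero, finite-dimensional, and stable under the group.

Put $\pi_i=\Pi^0/\varpi^i$. If $\SL_n(\Qp)$ acts trivially on $\pi_1$, then by perfectness it acts trivially on every $\pi_i$, and $\Pi$ is a character. Otherwise, Corollary \ref{cor:structure} and \S\ref{sec:HMS} give a $Q\in\{Q_1,Q_2\}$ with $\Ord_{Q^-}(\pi_1)\neq0$ and $\rH^1\Ord_{Q^-}(\pi_1)=0$. The maps $\Ord_{Q^-}(\pi_{i+1})\to\Ord_{Q^-}(\pi_i)$ are then surjective, so
$$\Ord_{Q^-}(\Pi^0)=\varprojlim_i\Ord_{Q^-}(\pi_i)$$
is nonzero. It is the unit ball of an admissible unitary representation of $M$ \cite[\S 3.4]{emerton1}. The group $\SL_{n-1}(\Qp)$ acts trivially on it, again by Corollary \ref{cor:structure} and perfectness. After extending scalars, it therefore contains a character $\chi$. Emerton's adjunction \cite[Thm. 4.4.6]{emerton1} gives a nonzero map from the continuous induction of $\chi$ to $\Pi$. Its image is closed by admissibility, so it is surjective.
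\end{proof}

\end{document}
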